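\documentclass[reqno,12pt]{amsart}

\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title[$C^1$ rigidity of endomorphisms of projective space]
{$C^1$ rigidity of holomorphic endomorphisms of projective space}
\author{Claude}
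\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the smooth conjugacy problem for holomorphic endomorphisms of $\PP^k$.
We prove that a $C^1$ diffeomorphism conjugating two endomorphisms of degree at
least two is a projective transformation, possibly followed by complex
conjugation. This holds in every dimension and degree, with no genericity
assumption. The regularity cannot be lowered to bi-Lipschitz.

It follows that the $C^1$ classification of endomorphisms is their algebraic
classification up to complex conjugation, and that only finitely many $C^1$
diffeomorphisms commute with a given endomorphism. We also exhibit two
endomorphisms of $\PP^2$ which are not $C^1$ conjugate, although their
differentials along corresponding cycles are conjugate over $\R$.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic map is also a smooth map of the underlying real manifold, and one
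may ask whether its smooth dynamics remembers the complex structure. In one
variable this question is well understood. Shub and Sullivan \cite{SS85} proved
that expanding Blaschke products with an absolutely continuous conjugacy on the
circle are M\"obius conjugate, and Ji--Xie \cite{JX23} obtained local $C^1$
rigidity theorems for Julia sets of rational maps.

In two variables, the problem was studied by Friedland--Milnor for polynomial
automorphisms of $\C^2$. Using the differentials at the fixed points, they showed
that $C^1$ conjugate quadratic H\'enon maps are polynomially conjugate, up to
complex conjugation \cite[Theorem~7.5]{FM89}. Cantat--Dujardin \cite{CD24}
reached the same conclusion for automorphisms of positive entropy of any degree,
provided that the conjugacy is real analytic and that some saddle point has two
non-real eigenvalues.

The other basic class of maps in several variables consists of the endomorphisms
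of $\PP^k$. Their holomorphic symmetries have been investigated in
\cite{Le11,Zh26}, but for $k\ge2$ we know of no previous solution of the smooth
conjugacy problem, even for real analytic conjugacies between generic maps. A
related theorem of Buzzard--Merenkov \cite{BM03} says that a bijection of $\C^k$
which conjugates \emph{every} holomorphic self-map to a holomorphic map is
holomorphic or antiholomorphic. For a single map, the difficulty is that the
derivative is not conformal. For instance, if $\lambda_1>\lambda_2>1$, the map
$(x,y)\mapsto(\lambda_1x,\lambda_2y)$ commutes with an infinite-dimensional
family of $C^1$ diffeomorphisms $(x+\phi(y),y)$.

In this paper, we settle the problem for all endomorphisms of $\PP^k$; we do not
treat polynomial automorphisms. Our main result (Theorem~\ref{thm_main}) is the
following. If $f$ and $g$ are endomorphisms of degree at least two and $h$ is a
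$C^1$ diffeomorphism of $\PP^k$ with $h\circ f=g\circ h$, then
$$
 h([x])=[Mx]\qquad\text{or}\qquad h([x])=[M\bar x]
$$
for some $M\in\mathrm{GL}_{k+1}(\C)$. Latt\`es maps, skew products and maps with
totally invariant subvarieties are all allowed. The statement is false for
bi-Lipschitz conjugacies (Examples~\ref{ex_power} and~\ref{ex_lattes}).

As in \cite{CD24}, we study the invariant complex structure obtained by pulling
back the standard one by $h$. We control it by means of the critical
hypersurfaces of the iterates of $f$. Their equations are compared by rescaling
at all small scales and using that the dominant term changes only finitely many
times. This technique comes from the $C^1$ and Lipschitz geometry of function
germs; see \cite{Ep76} for the leading homogeneous part and \cite{KP13,Ng26} for
intermediate scales. The proof also uses the Poincar\'e--Dulac theorem, the
equidistribution theorems for $f$, and elementary Nevanlinna theory.

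Section~\ref{section2} shows that the critical hypersurfaces support $k$
algebraically independent rational functions. Section~\ref{section3} shows that
$h$ preserves these functions up to continuous units and that $h$ is triangular
in Poincar\'e--Dulac coordinates. The main theorem is proved in
Section~\ref{section3.4}. Section~\ref{section4} contains the examples.

\section{Critical hypersurfaces and Poincar\'e maps}\label{section2}

Let $f$ be a holomorphic endomorphism of $\PP^k$, $k\ge1$, of degree $d\ge2$. It
is induced by a map $F=(F_0,\ldots,F_k)$ of $\C^{k+1}$ whose components are forms
of degree $d$ with no common zero other than the origin. The critical set
$\Crit(f^n)$ is the nonempty hypersurface $\{\det DF^n=0\}$.

A \emph{critical hypersurface} of $f$ is an irreducible component of
$\Crit(f^n)$ for some $n\ge1$. We denote by $\U$ the group of nonzero rational
functions on $\PP^k$ whose divisors are supported on critical hypersurfaces.
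Since $f^{-1}(\Crit(f^n))\subset\Crit(f^{n+1})$, we have $R\circ f\in\U$ for
every $R\in\U$.

Let $\mu$ be the equilibrium measure of $f$. Its support contains a repelling
periodic point $p$, and the preimages of every point outside a pluripolar set
equidistribute towards $\mu$; see \cite{BD99} and \cite[Section~1.4]{DS10}. A
conjugacy between two maps also conjugates their iterates, so we shall assume
that $p$ is fixed.

By the Poincar\'e--Dulac theorem (see \cite{Be06}), the germ of $f$ at $p$ is
holomorphically conjugate to a polynomial automorphism $\Lambda$ of $\C^k$ with
only resonant terms, and $\Lambda^{-n}\to0$ locally uniformly. The local
conjugacy extends, by the formula $\sigma=f^n\circ\sigma\circ\Lambda^{-n}$, to a
holomorphic map
\begin{equation}\label{eq_poincare}
 \sigma:\C^k\to\PP^k,\qquad f\circ\sigma=\sigma\circ\Lambda,\qquad\sigma(0)=p,
\end{equation}
with $D\sigma(0)$ invertible. We call $\sigma$ the \emph{Poincar\'e map}. Every
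neighbourhood of $p$ has positive measure, hence contains preimages of almost
every point. Thus $\sigma(\C^k)$ is dense in $\PP^k$.

\subsection{The functions supported on critical hypersurfaces}

The map $f$ may have only finitely many critical hypersurfaces, and they may all
pass through one point. The next proposition shows that there are nevertheless
enough of them.

\begin{proposition}\label{prop_field}
The group $\U$ contains $k$ algebraically independent functions.
\end{proposition}

\begin{proof}
Let $S=\C[x_0,\ldots,x_k]$. Let $\mathcal R\subset S$ be the subalgebra generated
by the irreducible equations of the critical hypersurfaces, and let $K$ be its
fraction field. Then $F^*\mathcal R\subset\mathcal R$. It suffices to prove that
$K$ has transcendence degree $k+1$. Indeed, if $P_0,\ldots,P_k$ are algebraically
independent equations, then the functions $P_i^{\deg P_0}/P_0^{\deg P_i}$,
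$1\le i\le k$, are algebraically independent.

For $n\ge1$, let $K_n$ be the field generated by $K$ and the components of $F^n$.
Then
$$
 K_{n+1}\subset K_n,\qquad F^*K_n\subset K_{n+1}.
$$
Since $F^n$ is finite, $S_n=S\cap K_n$ is the integral closure of $(F^n)^*S$ in
$K_n$. Hence $F^n$ factors through a finite map
$\pi_n:\C^{k+1}\to\operatorname{Spec}S_n$ onto a normal variety.

The map $\pi_n$ is unramified in codimension one. Indeed, if it were ramified
along a prime divisor $\{P=0\}$, so would be $F^n$. Then
$P\in\mathcal R\subset S_n$, and $S_n$ would contain a function vanishing to order
one along this divisor, which is absurd. After removing subsets of codimension at
least two, $\pi_n$ is therefore an unramified covering with simply connected total
space. It follows that $\pi_n$ is the quotient by a finite group $G_n$ of
automorphisms of $\C^{k+1}$. The dilations preserve $K_n$, so they normalize
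$G_n$. Since $\C^*$ has no nontrivial finite quotient, they commute with $G_n$.
We obtain linear groups
$$
 G_1\subset G_2\subset\cdots\subset G:=\bigcup_nG_n\subset\mathrm{GL}_{k+1}(\C),
$$
which fix $\mathcal R$ pointwise.

We show that $G$ is finite. If $a\in G_{n+1}$, then
$\pi_n\circ F\circ a=\pi_n\circ F$, so $F\circ a=b\circ F$ for some $b\in G_n$.
Thus $G$ preserves the linear span $V$ of $F_0,\ldots,F_k$. Suppose that $G$ is
infinite. The identity component of its Zariski closure contains infinitely many
elements of finite order, so it is not unipotent and contains a copy of $\C^*$.
This $\C^*$ preserves $V$ and fixes $\mathcal R$ pointwise. Choose coordinates
$x_i$ and a basis of $V$ consisting of weight vectors. Inverting the action if
necessary, we may assume that the largest weight $w$ of a coordinate is positive.
Let $x_0,\ldots,x_{e-1}$ be the coordinates of weight $w$.

The map $F$ has no nontrivial zero on $\{x_e=\cdots=x_k=0\}$, so at least $e$
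elements of our basis of $V$ are nonzero on this subspace. Choose $e$ of them.
They have weight $dw$, and hence involve only $x_0,\ldots,x_{e-1}$. Consequently,
their Jacobian determinant $\Delta$ with respect to these variables divides
$\det DF$, and so $\Delta\in\mathcal R\setminus\{0\}$. But $\Delta$ has weight
$e(d-1)w\ne0$. This contradiction proves that $G$ is finite.

Now suppose that $K$ has transcendence degree $k+1-m$ with $m\ge1$. Choose a
transcendence basis $P=(P_1,\ldots,P_{k+1-m})$ of $K$ in $\mathcal R$. Let $x$ be
a very general point of $\C^{k+1}$, and let $Z$ be the component through $x$ of
the fibre of $P$. Then $\dim Z=m$, and every element of $\mathcal R$, being
algebraic over $\C(P)$, is constant on $Z$. In particular, $P\circ F^n$ is
constant on $Z$. As $P$ is a submersion at $F^n(x)$, the variety $F^n(Z)$ is a
component of a fibre of $P$. Its degree is at most $\prod_i\deg P_i$ by
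B\'ezout's inequality.

The generators of $S_n$ are rational expressions in the components of $F^n$ and
elements of $\mathcal R$, with denominators that do not vanish at $x$. So, on a
dense open subset of $Z$, the map $\pi_n$ factors through $F^n$. This gives
$\deg(F^n|_Z)\le|G|$. Since $F$ extends to an endomorphism of $\PP^{k+1}$ of
degree $d$, the projection formula yields
$$
 d^{mn}\deg Z=\deg(F^n|_Z)\,\deg F^n(Z)\le|G|\prod_i\deg P_i
$$
for every $n$, which is impossible.
\end{proof}

\section{\texorpdfstring{$C^1$}{C1} conjugacies}\label{section3}

Throughout this section, $g$ is another endomorphism of $\PP^k$ and $h$ is a
$C^1$ diffeomorphism such that $h\circ f=g\circ h$. Let $\kappa$ be the complex
conjugation of $\PP^k$, and put $\bar g=\kappa\circ g\circ\kappa$. Replacing
$(h,g)$ by $(\kappa\circ h,\bar g)$ if necessary, we assume that
\begin{equation}\label{eq_normalization}
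 h^*=\mathrm{id}\quad\text{on }H^2(\PP^k,\Z).
\end{equation}
Then $h$ acts trivially on homology and preserves the orientation. We shall prove
that $h$ is holomorphic.

\subsection{The pulled-back complex structure}

A complex analytic set is smooth at a point if and only if it is a $C^1$
submanifold near that point, because the tangent spaces of such a submanifold are
complex by continuity. Hence a $C^1$ diffeomorphism carrying one analytic set
onto another preserves regular points and irreducible components.

\begin{proposition}\label{prop_normal}
Let $Z$ be a critical hypersurface of $f$. Then $h(Z)$ is a critical hypersurface
of $g$ of the same degree. At every regular point of $Z$, the map induced by $Dh$
between the normal lines of $Z$ and $h(Z)$ is complex linear.
\end{proposition}

\begin{proof}
Let $Z$ be a component of $\Crit(f^n)$. By the chain rule,
$h(\Crit(f^n))=\Crit(g^n)$, so $h(Z)$ is a critical hypersurface. In homology,
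$[Z]=h_*[Z]=\pm[h(Z)]$. Both degrees are positive, so they are equal and the sign
is $+$. Thus $h$ preserves the orientation of $Z$, and therefore that of its
normal lines.

At a general point $x$ of $Z$, both $f^n$ at $x$ and $g^n$ at $h(x)$ have the
form $(w,y)\mapsto(w,y^m)$ in suitable local coordinates, where $m\ge2$ is their
common local degree. Let $b_1$ and $b_2$ be the last components of $h$ near $x$
and near $f^n(x)$. Then
$$
 b_2(0,t^my^m)=b_1(0,ty)^m .
$$
Dividing by $t^m$ and letting $t\to0^+$, we get
$$
 \alpha_2y^m+\beta_2\bar y^m=(\alpha_1y+\beta_1\bar y)^m,
$$
where $y\mapsto\alpha_iy+\beta_i\bar y$ is the derivative of $b_i(0,\cdot)$ at
$0$. The coefficient of $y^{m-1}\bar y$ gives $\alpha_1\beta_1=0$. Since the
normal orientation is preserved, $\beta_1=0$. The assertion extends to all regular
points by continuity.
\end{proof}

Let $J$ be the complex structure of $\PP^k$. Consider the continuous real
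endomorphisms of the tangent bundle
$$
 J'=Dh^{-1}\,J\,Dh,\qquad A=-JJ',\qquad N=A-\mathrm{id}.
$$
They all commute with $Df$. We have $JA=J'=A^{-1}J$, and therefore
\begin{equation}\label{eq_N}
 J'-J=JN=-A^{-1}NJ.
\end{equation}
In particular, the kernels and images of the powers of $N$ are invariant under
both $J$ and $J'$. The same holds on any subquotient of a tangent space on which
$J$ and $J'$ act.

\begin{proposition}\label{prop_nilpotent}
The endomorphism $N$ is nilpotent at every point.
\end{proposition}

\begin{proof}
The characteristic polynomials of $N(x)$ and $N(f(x))$ agree outside $\Crit(f)$,
hence everywhere. By \eqref{eq_poincare}, the characteristic polynomial of
$N(\sigma(z))$ is a continuous $\Lambda$-invariant function of $z$, so it is
constant. As $\sigma$ has dense image, the characteristic polynomial of $N$ is
constant on $\PP^k$. We obtain a continuous splitting into $Df$-invariant complex
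subbundles
$$
 T\PP^k=E_0\oplus E_1,\qquad E_0=\ker N^{2k},\quad E_1=\im N^{2k}.
$$

Let $Z$ be a component of $\Crit(f)$. On a Zariski dense open subset of $Z$, the
kernel of $Df$ is a complex line transverse to $Z$. This line is invariant under
$J'$, and $J'=J$ on it by Proposition~\ref{prop_normal}. So it lies in $E_0$.
Hence $Df:E_1\to f^*E_1$ is an isomorphism outside an algebraic set of codimension
at least two. Restricting to a general line gives $c_1(E_1)=d\,c_1(E_1)$, that is,
$c_1(E_1)=0$.

Regard the total Chern classes as polynomials in the hyperplane class $t$. Since
the ranks of $E_0$ and $E_1$ add up to $k$, we have in $\Z[t]$
$$
 c(E_0)\,c(E_1)=(1+t)^{k+1}-t^{k+1}
 =\prod_{\zeta^{k+1}=1,\ \zeta\ne1}\bigl(1+(1-\zeta)t\bigr).
$$
This polynomial has degree exactly $k$, so $c(E_1)$ is the product of
$\operatorname{rank}E_1$ of these factors. Each $1-\zeta$ has positive real part.
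Thus $c_1(E_1)=0$ forces $E_1=0$.
\end{proof}

\subsection{Invariance of the critical equations}

\begin{proposition}\label{prop_unit}
For every $R\in\U$, there are a rational function $R'$ and a continuous function
$v_R:\PP^k\to\C$ such that
\begin{equation}\label{eq_unit}
 R'\circ h=e^{v_R}R
\end{equation}
outside the support of $\dv R$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop_normal}, the divisor $h(\dv R)$ has degree zero, so it
is the divisor of a rational function $R'$. Since $\PP^k$ is simply connected, it
suffices to prove the following local statement. Let $Z$ be a critical
hypersurface, let $x_0\in Z$, and let $P$ and $P'$ be reduced polynomial equations
of $Z$ and $h(Z)$ in affine charts around $x_0$ and $h(x_0)$. Then
$$
 u=\frac{P'\circ h}{P}
$$
has a finite nonzero limit at $x_0$.

At a regular point, choose coordinates $(w,y)$ with $P=y$, and put $b=P'\circ h$.
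Then
$$
 u(w,y)=\int_0^1\Bigl(b_y(w,ty)+\frac{\bar y}{y}\,b_{\bar y}(w,ty)\Bigr)dt .
$$
By Proposition~\ref{prop_normal}, $b_{\bar y}(w,0)=0$ and $b_y(w,0)\ne0$, which
gives the statement.

Now let $x_0$ be arbitrary. We have shown that $u$ is continuous and nonzero on a
small ball around $x_0$ with the singular set of $Z$ removed. This set is simply
connected. Hence $u$ has winding number zero along every loop near $x_0$ which
avoids $Z$.

Put $L=Dh(x_0)$ and $m=\deg Z$. For $x$ near $x_0$, define
$$
 p_x(w)=P(x+w),\qquad q_x(w)=P'(h(x)+Lw).
$$
These are polynomials in $w,\bar w$ of degree at most $m$. On the space of such
polynomials, fix a Hermitian product for which the homogeneous components $p_i$ of
a polynomial $p$ are orthogonal. For $r>0$, let
$\langle p,q\rangle_r=\sum_ir^{2i}\langle p_i,q_i\rangle$, with norm
$\|\cdot\|_r$.

\begin{claim}\label{claim_scale}
For every $\eps>0$, there are $r_0>0$ and a neighbourhood $W$ of $x_0$ with the
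following property. For $x\in W$ and $0<r\le r_0$, there is $c=c(x,r)\in\C^*$ such
that
\begin{equation}\label{eq_scale}
 \|q_x-c\,p_x\|_r\le\eps\,|c|\,\|p_x\|_r .
\end{equation}
\end{claim}

Suppose that this fails along sequences $x_n\to x_0$ and $r_n\to0$. After
multiplying by positive constants and passing to a subsequence, the polynomials
$P(x_n+r_nw)$ and $P'(h(x_n)+r_nw)$ converge to nonzero holomorphic polynomials
$Q$ and $Q'$. Since $h$ is a $C^1$ diffeomorphism,
$$
 \frac{h(x_n+r_nw)-h(x_n)}{r_n}\longrightarrow Lw
$$
locally uniformly, and the inverse maps converge to $L^{-1}$. By Hurwitz's
theorem, $L$ maps $\{Q=0\}$ onto $\{Q'=0\}$.

Let $I=\im N(x_0)$, and let $T$ be the tangent space of $\{Q=0\}$ at a regular
point. Then $T$ is invariant under $J$ and $J'(x_0)$. On the complex line
$\C^k/T$, the endomorphism $N(x_0)$ is nilpotent and has $J$-invariant kernel, so
it is zero. Thus $I\subset T$. For $v\in I$, each irreducible factor of $Q$
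therefore divides its own derivative along $v$, and this derivative must vanish.
So $Q$ is invariant under translations by $I$. Likewise, $Q'$ is invariant under
the complex subspace $L(I)$. By \eqref{eq_N}, $L$ induces a complex linear map
$\C^k/I\to\C^k/L(I)$. Hence $Q'\circ L$ is a holomorphic polynomial with the same
zero set as $Q$.

Outside this zero set, $(Q'\circ L)/Q$ is a locally uniform limit of positive
multiples of $u(x_n+r_nw)$. Its winding numbers are thus zero, so the
multiplicities of the two polynomials agree. Therefore $Q'\circ L$ is a nonzero
constant multiple of $Q$. Then \eqref{eq_scale} holds for large $n$, and the claim
follows.

It remains to see that the errors in \eqref{eq_scale} do not accumulate over the
scales. Take $\eps$ small; all implied constants below depend only on $m$. Fix
$x\in W\setminus Z$. Call a degree $i$ \emph{dominant at scale $r$} if it
maximizes $r^i\|p_{x,i}\|$. In that case
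$\|p_x\|_r\le\sqrt{m+1}\,r^i\|p_{x,i}\|$, and for $r\le r_0$ the inequality
\eqref{eq_scale} gives
\begin{equation}\label{eq_dominant}
 c_i(x):=\frac{\langle q_{x,i},p_{x,i}\rangle}{\|p_{x,i}\|^2}
 =c(x,r)\bigl(1+O(\eps)\bigr).
\end{equation}
The left-hand side does not depend on $r$. The scales at which a given degree is
dominant form a closed interval of $(0,\infty)$, and at most $m+1$ such intervals
cover $(0,r_0]$. For small $r$ the dominant degree is $0$, and $c_0(x)=u(x)$.
Applying \eqref{eq_dominant} at the common endpoints of consecutive intervals and
at $r_0$, we obtain
$$
 u(x)=c(x,r_0)\bigl(1+O(\eps)\bigr)=\gamma(x)\bigl(1+O(\eps)\bigr),
 \qquad
 \gamma(x):=\frac{\langle q_x,p_x\rangle_{r_0}}{\|p_x\|_{r_0}^2}.
$$
The function $\gamma$ is continuous on $W$, and it does not vanish there by
\eqref{eq_scale}. Hence $u(x)/u(x')=1+O(\eps)$ for all $x,x'\notin Z$ close enough
to $x_0$. Since $\eps$ is arbitrary, $u$ has a finite nonzero limit at $x_0$.
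\end{proof}

\subsection{The conjugacy in Poincar\'e coordinates}

The point $h(p)$ is a repelling fixed point of $g$. Let $\sigma'$ and $\Lambda'$
be the corresponding Poincar\'e map and normal form. The germ
$H=\sigma'^{-1}\circ h\circ\sigma$ extends, by the formula
$H=\Lambda'^{\,n}\circ H\circ\Lambda^{-n}$, to a $C^1$ diffeomorphism of $\C^k$
such that
\begin{equation}\label{eq_H}
 H\circ\Lambda=\Lambda'\circ H,\qquad h\circ\sigma=\sigma'\circ H .
\end{equation}

\begin{proposition}\label{prop_triangular}
In suitable complex linear coordinates on the source and the target,
$$
 H_i(z)=z_i+\phi_i(z_{i+1},\ldots,z_k),\qquad i=1,\ldots,k,
$$
where the $\phi_i$ are $C^1$ functions.
\end{proposition}

\begin{proof}
Let $\rho_1>\cdots>\rho_s>1$ be the moduli of the eigenvalues of $B=D\Lambda(0)$,
and let $\C^k=V_1\oplus\cdots\oplus V_s$ be the corresponding decomposition. Let
$\delta$ be multiplication by $\rho_i$ on $V_i$. Since $\Lambda$ has only resonant
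terms, it commutes with $\delta$, and the $V_i$-component of $\Lambda-B$ depends
only on the components in $V_{i+1},\ldots,V_s$. Thus
$\Upsilon=\delta^{-1}\Lambda$ is block triangular, and its diagonal blocks are
linear with eigenvalues of modulus one. By descending induction on $i$, the maps
$\Upsilon^{-n}$ grow at most polynomially in $n$ on compact sets. By Cauchy's
estimates, so do their derivatives.

Let $v=v_1+\cdots+v_i$, with $v_l\in V_l$ and $v_i\ne0$. Let $a$ be the least
integer such that the $a$-th power of the nilpotent part of $B$ kills $v_i$. The
$V_l$-component of $D\Lambda^{-n}(z)v=\delta^{-n}D\Upsilon^{-n}(z)v$ is zero for
$l>i$, equals $B^{-n}v_i$ for $l=i$, and is $O(n^C\rho_l^{-n})$ for $l<i$. Hence,
for every $z$,
\begin{equation}\label{eq_rate}
 \|D\Lambda^{-n}(z)v\|\asymp n^{a-1}\rho_i^{-n}\qquad(n\to\infty).
\end{equation}
Ordering vectors by the rate \eqref{eq_rate} defines a flag of complex subspaces
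of $\C^k$ which does not depend on $z$. On each graded piece, $D\Lambda(z)$ induces
a constant diagonalizable map $\Theta$ whose eigenvalues all have the same modulus
$\rho_i$. We choose a norm for which $\Theta$ is a similarity. We do the same for
$\Lambda'$.

By \eqref{eq_H},
$$
 DH(\Lambda^{-n}z)\,D\Lambda^{-n}(z)=D\Lambda'^{\,-n}(H(z))\,DH(z).
$$
Since $\Lambda^{-n}z\to0$, the map $DH(z)$ preserves the rates, and so carries the
first flag onto the second. Let $M(z)$ be the real linear map that it induces on a
graded piece. Then $M(z)=\Theta'^{\,n}M(\Lambda^{-n}z)\Theta^{-n}$, where $\Theta$
and $\Theta'$ are similarities of the same ratio. Therefore
$$
 \|M(z)-M(0)\|=\|M(\Lambda^{-n}z)-M(0)\|\longrightarrow0,
$$
and $M$ is constant.

Identify $\C^k$ with $T_p\PP^k$ by $D\sigma(0)$. The flag is invariant under $J$
and $J'(p)$, and $N(p)$ is nilpotent on each graded piece. Refine the flag by the
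kernels of the powers of $N(p)$ on these pieces. By \eqref{eq_N}, the new flag is
invariant under $J$ and $J'(p)$, and these two structures agree on its graded
pieces. Refine it further to any complete complex flag. Since the maps $M$ are
constant, $DH(z)$ carries this flag onto a complete complex flag independent of
$z$, and induces constant complex linear maps on the one-dimensional quotients.
Coordinates adapted to the two flags give the stated form.
\end{proof}

\subsection{Rigidity of the conjugacy}\label{section3.4}

We will use the basic properties of the Nevanlinna characteristic $T(r,\cdot)$ of
meromorphic functions and entire curves; see \cite{NW14}. It is subadditive on
sums, products and quotients of functions, up to $O(1)$, and
$T(r,ce^{\alpha t})=|\alpha|r/\pi+O(1)$ for $c\ne0$. If
$\zeta^m+\beta_1\zeta^{m-1}+\cdots+\beta_m=0$, then
\begin{equation}\label{eq_root}
 T(r,\zeta)\le\sum_iT(r,\beta_i)+O(1).
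\end{equation}
For $\psi:\C\to\PP^k$, a rational function $R$ and affine coordinates
$\zeta_1,\ldots,\zeta_k$, all defined along $\psi$, we have
\begin{equation}\label{eq_nevanlinna}
\begin{gathered}
 T(r,R\circ\psi)\le(\deg R)\,T(r,\psi)+O(1),\qquad
 T(r,\psi)\le\sum_lT(r,\zeta_l\circ\psi)+O(1),\\
 T(r,f\circ\psi)=d\,T(r,\psi)+O(1).
\end{gathered}
\end{equation}

\begin{theorem}[$C^1$ rigidity]\label{thm_main}
Let $f$ and $g$ be holomorphic endomorphisms of $\PP^k$ of degree at least two,
and let $h$ be a $C^1$ diffeomorphism of $\PP^k$ such that $h\circ f=g\circ h$.
Then $h$ or $\kappa\circ h$ belongs to $\mathrm{PGL}_{k+1}(\C)$.
\end{theorem}

\begin{proof}
We keep the normalization \eqref{eq_normalization}. It is enough to prove that $H$
is holomorphic. Indeed, by \eqref{eq_H}, $Dh$ is then complex linear on a dense
set, hence everywhere, and $h$ is an automorphism of $\PP^k$.

Suppose that $H$ is not holomorphic. In the coordinates of
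Proposition~\ref{prop_triangular}, let $j$ be the least index with
$\partial H/\partial\bar z_j\not\equiv0$. Then $j\ge2$. Write $z=(x,y)$, where
$x=(z_1,\ldots,z_{j-1})$. The map $H$ is holomorphic in $x$. So is
$\partial H/\partial\bar z_j$, because the difference quotients of $H$ converge
locally uniformly. There is a unique continuous vector field
$X=\sum_{i<j}X_i\,\partial/\partial z_i$ such that
\begin{equation}\label{eq_X}
 XH_i=\frac{\partial H_i}{\partial\bar z_j},\qquad i=1,\ldots,k .
\end{equation}
Indeed, both sides vanish for $i\ge j$, and the equations for $i<j$ form a
unipotent triangular system. Moreover, $X\not\equiv0$, each $X_i$ is holomorphic
in $x$, and $X_i$ does not depend on $z_1,\ldots,z_i$. On each slice
$\{y=\text{const}\}$, the flow of $X$ is thus obtained by successive integrations
of entire functions, and is defined for all complex times. For every $z$, we get an
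entire curve
$$
 \psi_z:\C\to\PP^k,\qquad\psi_z(t)=\sigma\bigl(\exp(tX)z\bigr).
$$

Let $R\in\U$, and let $R'$ and $v_R$ be any pair satisfying \eqref{eq_unit}. Let
$\Sigma_R$ be the preimage under $\sigma$ of the support of $\dv R$, a proper
analytic subset of $\C^k$. The function $w_R=v_R\circ\sigma$ is continuous and
bounded, and
\begin{equation}\label{eq_w}
 (R'\circ\sigma')\circ H=e^{w_R}\,R\circ\sigma\qquad\text{outside }\Sigma_R .
\end{equation}
Hence, outside $\Sigma_R$, the function $w_R$ is $C^1$ and holomorphic in $x$. By
the Riemann extension theorem and Liouville's theorem, it is constant on every
slice not contained in $\Sigma_R$. By continuity, it does not depend on $x$.

By \eqref{eq_X}, the operator $\partial/\partial\bar z_j-X$ kills the left-hand
side of \eqref{eq_w}. Applying it to the right-hand side gives
\begin{equation}\label{eq_aR}
 a_R:=\frac{X(R\circ\sigma)}{R\circ\sigma}
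 =\frac{\partial w_R}{\partial\bar z_j}\qquad\text{outside }\Sigma_R .
\end{equation}
In particular, $a_R$ does not depend on $x$. Therefore
\begin{equation}\label{eq_exponential}
 R(\psi_z(t))=R(\sigma(z))\,e^{a_R(z)t}\qquad\text{for }z\notin\Sigma_R .
\end{equation}

By Proposition~\ref{prop_field}, we may fix algebraically independent
$R_1,\ldots,R_k\in\U$. Let $\Omega\subset\C^k$ be the dense open set of points
outside all $\Sigma_{R_i}$ at which the differentials of the $R_i\circ\sigma$ are
independent. The map
$$
 a=(a_{R_1},\ldots,a_{R_k}):\Omega\to\C^k
$$
is continuous, and it is nonzero wherever $X\ne0$. For $\alpha\in\C^k$, let
$\xi_\alpha$ be the derivation of $\C(\PP^k)$ with $\xi_\alpha R_i=\alpha_iR_i$.
Define the linear subspace
$$
 \mathfrak t=\{\alpha\in\C^k:\ \xi_\alpha R/R\text{ is constant for every }R\in\U\}.
$$
For each $R\in\U$, the constant $\ell_R(\alpha)=\xi_\alpha R/R$ is a linear form on
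$\mathfrak t$.

\begin{claim}\label{claim_torus}
We have $a(\Omega)\subset\mathfrak t$, and $a_R=\ell_R\circ a$ on
$\Omega\setminus\Sigma_R$ for every $R\in\U$.
\end{claim}

Fix $R$, and let $\Phi(Y_1,\ldots,Y_k,Y)$ be the irreducible polynomial with
$\Phi(R_1,\ldots,R_k,R)=0$. A nonempty proper subsum of the terms of $\Phi$ is not
divisible by $\Phi$, so it does not vanish identically on $(R_1,\ldots,R_k,R)$. For
$z\in\Omega\setminus\Sigma_R$ outside a proper analytic set, none of these subsums
vanishes at $\sigma(z)$. Substitute \eqref{eq_exponential} into the relation
$\Phi=0$. Distinct exponentials are linearly independent, so the terms with a given
exponent add up to zero. By the choice of $z$, only one exponent occurs. In other
words, $\Phi$ is homogeneous for the complex weights $(a(z),a_R(z))$. Euler's
identity, evaluated at $(R_1,\ldots,R_k,R)$, reads
$$
 \sum_ia_{R_i}(z)R_i\,\Phi_{Y_i}+a_R(z)R\,\Phi_Y=0 .
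$$
On the other hand, applying $\xi_{a(z)}$ to the relation gives
$$
 \sum_ia_{R_i}(z)R_i\,\Phi_{Y_i}+(\xi_{a(z)}R)\,\Phi_Y=0 .
$$
Since $\Phi_Y(R_1,\ldots,R_k,R)\ne0$, we get $\xi_{a(z)}R=a_R(z)R$. The set of
$\alpha$ for which $\xi_\alpha R/R$ is constant is a linear subspace, hence closed,
and the claim follows by continuity.

\begin{claim}\label{claim_bounded}
For every $z\in\Omega$,
$$
 \sup_{n\ge0}\ \max_{1\le i\le k}\bigl|\ell_{R_i\circ f^n}(a(z))\bigr|<\infty .
$$
\end{claim}

Let $\mathfrak b\subset\mathfrak t$ be the linear subspace of vectors at which the
forms $\ell_{R_i\circ f^n}$ stay bounded. For $R=R_i\circ f^n$, we may take
$R'=R_i'\circ g^n$ and $v_R=v_{R_i}\circ f^n$ in \eqref{eq_unit}. Then
$|w_R|\le\max|v_{R_i}|$, independently of $n$. For a test function $\chi$ on
$\Omega$, formula \eqref{eq_aR} and Claim~\ref{claim_torus} give
$$
 \ell_R\Bigl(\int\chi\,a\Bigr)
 =\int\chi\,\frac{\partial w_R}{\partial\bar z_j}
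 =-\int w_R\,\frac{\partial\chi}{\partial\bar z_j}.
$$
The integration by parts is valid because $w_R$ and $\partial w_R/\partial\bar z_j$
are bounded on the support of $\chi$, and almost every line parallel to the
$z_j$-axis meets $\Sigma_R$ in a discrete set. The right-hand side is bounded
independently of $n$, so $\int\chi\,a\in\mathfrak b$. Let $\chi$ tend to the Dirac
mass at $z$. As $\mathfrak b$ is finite-dimensional, it is closed, and we obtain
$a(z)\in\mathfrak b$. This proves the claim.

We now compare this bound with the growth of the iterates. Each affine coordinate
$\zeta_l$ satisfies a monic equation with coefficients in $\C(R_1,\ldots,R_k)$.
Choose $z\in\Omega$ with $a(z)\ne0$ such that, for every $n\ge0$, the point
$f^n(\sigma(z))$ avoids the hyperplane at infinity, the divisors of the $R_i$, and
the zeros of the denominators of these coefficients. This excludes only countably
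many proper analytic subsets. Put $\psi=\psi_z$. By \eqref{eq_exponential} and the
two claims,
$$
 R_i\circ f^n\circ\psi(t)=c_{i,n}\,e^{\alpha_{i,n}t},
 \qquad c_{i,n}\ne0,\qquad\sup_{i,n}|\alpha_{i,n}|<\infty .
$$
By \eqref{eq_root} and \eqref{eq_nevanlinna}, there is a constant $C$, independent
of $n$, such that
$$
 d^n\,T(r,\psi)=T(r,f^n\circ\psi)+O_n(1)\le Cr+O_n(1).
$$
Letting $r\to\infty$ and then $n\to\infty$, we find $T(r,\psi)=o(r)$. But for an
index $i$ with $a_{R_i}(z)\ne0$,
$$
 \frac{|a_{R_i}(z)|}{\pi}\,r=T(r,R_i\circ\psi)+O(1)\le(\deg R_i)\,T(r,\psi)+O(1).
$$
This contradiction shows that $H$ is holomorphic.
\end{proof}

\begin{corollary}\label{cor_main}
Let $f$ and $g$ be endomorphisms of $\PP^k$ of degree at least two.
\begin{enumerate}
\item They are $C^1$ conjugate if and only if $f$ is conjugate to $g$ or to
$\bar g$ by an element of $\mathrm{PGL}_{k+1}(\C)$.
\item The group of $C^1$ diffeomorphisms of $\PP^k$ commuting with $f$ is finite.
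\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion is immediate from Theorem~\ref{thm_main}. By the same theorem,
the stabilizer of $f$ in $\mathrm{PGL}_{k+1}(\C)$ has index at most two in the
group of the second assertion. This stabilizer is finite \cite{Le11}.
\end{proof}

\section{Examples}\label{section4}

The first two examples are classical constructions. They show that neither
assertion of Corollary~\ref{cor_main} extends to bi-Lipschitz homeomorphisms.

\begin{example}\label{ex_power}
Let $f=[x_0^d:\cdots:x_k^d]$. For $s\in\R$, put
$$
 h_s=\bigl[x_0|x_0|^{is}:\cdots:x_k|x_k|^{is}\bigr].
$$
The map $x\mapsto x|x|^{is}$ is a multiplicative bi-Lipschitz homeomorphism of $\C$
which preserves the modulus. So the $h_s$ form a one-parameter group of
bi-Lipschitz homeomorphisms of $\PP^k$ commuting with $f$. For $s\ne0$, the map
$h_s$ is neither holomorphic nor antiholomorphic, although it is real analytic
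outside the coordinate hyperplanes.
\end{example}

\begin{example}\label{ex_lattes}
For an elliptic curve $E$, let $f_E$ be the Latt\`es map induced on
$E/\{\pm1\}\simeq\PP^1$ by multiplication by $2$. For any two curves $E$ and $E'$,
there is a real linear isomorphism $z\mapsto\alpha z+\beta\bar z$ from $E$ to $E'$.
It descends to a conjugacy between $f_E$ and $f_{E'}$, which is a diffeomorphism
outside the four branch values. Near these, in the coordinate $w=z^2$, it reads
$$
 w\longmapsto\alpha^2w+2\alpha\beta|w|+\beta^2\bar w,
$$
and its inverse has the same form. Thus all the maps $f_E$ are bi-Lipschitz
conjugate. However, the cross-ratio of the four postcritical points varies with
$E$, so these maps fall into uncountably many $C^1$ conjugacy classes.
\end{example}

The last example shows that the conjugacy has to be defined on all of $\PP^k$. It
also shows that Corollary~\ref{cor_main} cannot be deduced from the real conjugacy
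classes of the differentials at periodic points, which is how quadratic H\'enon
maps are treated in \cite{FM89}.

\begin{example}\label{ex_periodic}
Consider the endomorphisms of $\PP^2$ which extend
$$
 f(z,w)=(z^2+iz,\ w^2+iw),\qquad g(z,w)=(z^2+iz,\ w^2-iw).
$$
On $\C^2$, they are conjugate by $(z,w)\mapsto(z,\bar w)$. On the line at infinity,
both restrict to $[z:w]\mapsto[z^2:w^2]$. The differentials of $f$ and $g$ vanish
at $[1:0:0]$ and $[0:1:0]$. At every other point of period $n$ on this line, $Df^n$
and $Dg^n$ both have eigenvalues $0$ and $2^n$. Hence there is a bijection between
the cycles of $f$ and those of $g$ which preserves periods and real conjugacy
classes of differentials.

The eigenvalues of $Df$ at the origin are $(i,i)$. At the four fixed points of $g$
in $\C^2$, the eigenvalues are
$$
 (i,-i),\qquad(i,2+i),\qquad(2-i,-i),\qquad(2-i,2+i),
$$
and every fixed point at infinity has a zero eigenvalue. So neither $g$ nor
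$\bar g$ has a fixed point with eigenvalues $(i,i)$. By Corollary~\ref{cor_main},
$f$ and $g$ are not $C^1$ conjugate on $\PP^2$.
\end{example}

\end{document}
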